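\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\ee}{\mathsf e}
\newcommand{\ff}{\mathsf f}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Essential spectral gaps of random Schottky surfaces]{Essential spectral gaps of random Schottky surfaces via decoupling and a matrix Chernoff inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a convex co-compact hyperbolic surface whose limit set has dimension $\delta$, and let $G(X)$ be the infimum of the $\sigma$ for which $X$ has finitely many resonances in $\Re s\ge\sigma$. Jakobson and Naud conjectured that $G(X)=\delta/2$. We prove an asymptotic form of this conjecture for every $\delta\in(0,1)$. Take a random cover of $X$ of degree $n$ and perturb its gluing maps independently by $O(1/\log n)$. With high probability the new surface satisfies $G\le\delta/2+O(\sqrt{\log\log n/\log n})$, and for a Baire-generic perturbation it satisfies $G\ge\delta/2-o(1)$. The upper bound is reduced to an estimate on random submatrices of a Fourier matrix, which we obtain by decoupling and an iterated matrix Chernoff inequality.
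\end{abstract}

\maketitle

\section{Introduction}

\subsection{Problem statement}

Let $X=\Gamma\backslash\mathbb H^2$ be a non-elementary, orientable, convex co-compact hyperbolic surface of infinite area, and let $\delta=\delta(X)\in(0,1)$ be the dimension of its limit set. The Selberg zeta function
\[
Z_X(s)=\prod_{\gamma}\prod_{k\ge0}\big(1-e^{-(s+k)\ell_\gamma}\big),\qquad \Re s>\delta,
\]
is a product over the oriented primitive closed geodesics. It extends to an entire function whose non-real zeros are the non-real resonances of $X$; see \cite{Bor}. The decay of high-frequency waves on $X$ is governed by
\[
G(X):=\inf\{\sigma:\ Z_X\text{ has finitely many zeros in }\Re s\ge\sigma\}.
\]
The number $\frac12-G(X)$ is the essential spectral gap. Jakobson and Naud \cite{JN} conjectured that
\begin{equation}\label{conj}
G(X)=\delta(X)/2 .
\end{equation}

The classical upper bound is $G\le\min(\delta,\frac12)$. Naud \cite{Naud} proved that $G<\delta$. Dyatlov and Zahl \cite{DZa} reduced upper bounds to a fractal uncertainty principle for the limit set. By this route, Bourgain and Dyatlov obtained $G\le\delta-\varepsilon(\delta)$ in \cite{BD1} and $G<\frac12$ in \cite{BD2}. The explicit gains \cite{DJ2,JZ} are extremely small. In the other direction, \cite{JN} gives $G\ge\delta/2-\delta^2$ when $\delta\le\frac12$, and $G\ge\delta/2-\frac14$ for subgroups of arithmetic groups when $\delta>\frac12$.

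For random covers of $X$, Magee and Naud \cite{MN} excluded new resonances to the right of $3\delta/4$, and Calder\'on, Magee and Naud \cite{CMN} reached $\delta/2$. These theorems concern a fixed compact set of values of $s$, so they do not bound $G$. To our knowledge, for no $\delta\in(0,1)$ was either half of \eqref{conj} known to hold up to an arbitrarily small error on some surfaces of dimension close to $\delta$.

\subsection{Our contribution}

We prove both halves of \eqref{conj}, up to an error tending to zero, for small deformations of large covers of an arbitrary $X$. The upper bound holds with high probability. The lower bound holds on a dense $G_\delta$ set of deformations, and we do not prove it almost surely. The exact identity \eqref{conj} for an individual surface is not proved here.

The upper bound follows the scheme by which Chr\'etien and Darses \cite{CD} estimate a random principal submatrix. They make the rows independent of the columns by a random splitting, an idea going back to \cite{BT}. They then freeze one side, apply the matrix Chernoff inequality of \cite{Tropp} to the other, and control the norm this produces by the same inequality. We show that $G$ is bounded in terms of finitely many submatrices of Fourier matrices, whose rows and columns are selected by the same random limit set. Each row and column now depends on many variables, so we need a new decoupling inequality, and we run the scheme once per scale.

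The reduction to finite matrices extends the submultiplicativity found by Dyatlov and Jin \cite{DJ1} for discrete Cantor sets. Its proof is modelled on the butterfly algorithm \cite{CDY}. For discrete Cantor sets with random alphabets and $\delta<\frac23$, Eswarathasan and Han \cite{EH} proved the analogue of $G\le3\delta/4+o(1)$. Random shifts at every scale were used to obtain Fourier decay in \cite{Bluhm}. Our lower bound starts, as in \cite{JN}, from an exponential sum over closed geodesics; random parameters serve a similar purpose in \cite{Naud2}. Its new ingredient is a large family of geodesics that are determined by the gradients of their lengths.

\subsection{Additional notations}\label{not}

The group $\Gamma$ is a Schottky group \cite[Chapter 15]{Bor}. Thus there are $m\ge2$, disjoint compact intervals $I_1,\dots,I_{2m}\subset[0,1]$ with centres $c_a$, and generators $\gamma_a\in SL_2(\R)$ such that, with $\bar a=a\pm m$,
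\begin{equation}\label{pp}
\gamma_{\bar a}=\gamma_a^{-1},\qquad \gamma_a\big((\R\cup\{\infty\})\setminus I_{\bar a}^\circ\big)\subset I_a^\circ .
\end{equation}
(The usual intervals have been slightly enlarged.) The constants $c,C$ and those implied by $\asymp$ depend only on these data. From now on $\delta=\delta(X)$.

A cover of degree $n$ is given by permutations $\pi_1,\dots,\pi_m$ acting transitively on $\{1,\dots,n\}$. Its graph $\cH$ has an edge $\ee$ with label $a$ from $i$ to $\pi_a(i)$, and the reversed edge $\bar\ee$ has label $\bar a$. We call $\cH$ \emph{$R$-tangle-free}, as in \cite{Bord}, if every ball of radius $R$ contains at most one cycle. Throughout, $R$ is an integer larger than a constant, and $0<\eta\le1/R$.

To each edge $\ee$ with label $a\le m$, attach a vector $\omega_\ee$ in the open Euclidean ball of radius $\eta$ of $\mathfrak{sl}_2(\R)$, and set
\[
g_\ee=\gamma_a\exp(\omega_\ee),\qquad g_{\bar\ee}=g_\ee^{-1}.
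\]
We denote by $\Omega$ the set of all $\omega=(\omega_\ee)$, with the uniform probability. As $\eta$ is small, the $g_\ee$ satisfy the inclusions in \eqref{pp}.

All \emph{paths} are non-backtracking. For a path $w=\ee_1\cdots\ee_k$, we write $|w|=k$, $a(w)$ for the label of $\ee_k$, and $w^-=\ee_1\cdots\ee_{k-1}$. We set
\[
g_w=g_{\ee_1}\cdots g_{\ee_k},\qquad I_w=g_{w^-}(I_{a(w)}).
\]
The intervals $I_{w\ee}$ are disjoint and contained in $I_w$. The value of $|I_w|$ at $\omega=0$ is denoted by $\lambda_w$.

The $g_w$, for $w$ going from the vertex $1$ to itself, form a Schottky group $\Gamma_\omega$. Indeed, an edge $\ee$ with label $a\le m$ pairs the half-disc over $I_{\bar a}$, at its end, with a half-disc over a subinterval of $I_a$, at its origin. Each vertex thus carries the complement of $2m$ disjoint half-discs, and gluing these domains along a spanning tree gives a Schottky domain. We put $X_\omega=\Gamma_\omega\backslash\mathbb H^2$, so that $X_0$ is the cover itself. The limit set is $\Lambda_\omega=\bigcap_k\bigcup_{|w|=k}I_w$, where $w$ starts at the vertex $1$.

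A \emph{loop} is a closed, cyclically non-backtracking path. Up to rotation, loops $w$ correspond to the oriented closed geodesics of $X_\omega$, whose lengths we write $\ell_w=\ell_w(\omega)$.

Finally, $\|A\|$ is the operator norm and $\|A\|_p=(\E\|A\|^p)^{1/p}$.

\section{Preliminary results}

\subsection{On the intervals $I_w$}

For an oriented edge $\ee$ and $0<\rho\le1$, let $\cP_\ee(\rho)$ be the set of paths $u$ that begin with $\ee$, satisfy $\lambda_u\le\rho$, and have no shorter prefix with this property. This set does not depend on $\omega$, and its intervals $I_u$ are disjoint. The following estimates are standard for one group \cite[Section 2]{BD1}. We need them uniformly in $\cH$ and $\omega$.

\begin{lemm}\label{dist}
\begin{enumerate}
\item[(a)] We have $g_w'\asymp\|g_w\|^{-2}\asymp|I_w|$ on $I_b$ for $b\ne\overline{a(w)}$. Moreover, $|I_{uv}|\asymp|I_u||I_v|$ and $ce^{-C|w|}\le|I_w|\le Ce^{-c|w|}$. For loops, $e^{-\ell_w}\asymp|I_w|$ and $\ell_w\asymp|w|$.
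\item[(b)] We have $|\log(|I_w|/\lambda_w)|\le C+C\eta|w|$. For loops,
\[
|\ell_w(\omega)-\ell_w(0)|\le C\eta\,\ell_w(0),\qquad |\partial_\omega^\alpha\ell_w|\le C_\alpha|w|^{|\alpha|}\quad(\alpha\neq0).
\]
\item[(c)] If $u\in\cP_\ee(\rho)$, then $\lambda_u\asymp\rho$. For $\rho'\le\rho$, the path $u$ has $\asymp(\rho/\rho')^\delta$ extensions in $\cP_\ee(\rho')$.
\end{enumerate}
\end{lemm}

\begin{proof}
(a) Let $g_{21}$ be the lower left entry of $g_w$. Since $g_w^{-1}(\infty)\in I_{\overline{a(w)}}$, we have
\[
g_w'(x)=g_{21}^{-2}\,(x-g_w^{-1}(\infty))^{-2}\asymp g_{21}^{-2},\qquad x\in I_b.
\]
The inclusion $g_w(I_b)\subset[0,1]$ forces $|g_{21}|\ge c$. Together with $g_w^{\pm1}(\infty)\in[0,1]$ and $\det g_w=1$, this gives $\|g_w\|\asymp|g_{21}|$. Also $|I_w|\asymp\|g_{w^-}\|^{-2}\asymp\|g_w\|^{-2}$, and the chain rule gives the estimate for $I_{uv}$. The $I_{w\ee}$ are at least three disjoint subintervals of $I_w$, each of length $\asymp|I_w|$, whence the exponential bounds. For a loop, $e^{-\ell_w}$ is the derivative of $g_w$ at its attracting fixed point. Applying the exponential bounds to the powers of $w$ gives $\ell_w\asymp|w|$.

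(b) By (a), $\|g_{uv}\|\asymp\|g_u\|\|g_v\|$. The product rule then yields
\[
\|\partial^\alpha g_w\|\le C_\alpha|w|^{|\alpha|}\|g_w\|,\qquad
\Big\|\frac{d}{d\tau}g_w(\tau\omega)\Big\|\le C\eta|w|\,\|g_w(\tau\omega)\| .
\]
Integrating the second bound gives the first claim, and taking powers of $w$ gives the second. The third follows from the first bound, since $|\tr g_w|=2\cosh(\ell_w/2)\asymp\|g_w\|$ and $\ell_w\ge c$.

(c) The first claim follows from (a). At $\omega=0$, the Patterson--Sullivan measure of $I_u$ is $\asymp\lambda_u^\delta$ \cite[Section 2]{BD1}, which gives the second.
\end{proof}

The dimension of the limit set is the exponential growth rate of the number of closed geodesics. Hence (b) implies
\begin{equation}\label{dim}
|\delta(X_\omega)-\delta|\le C\eta .
\end{equation}

\subsection{On tangle-free graphs}

\begin{lemm}\label{tangle}
Let $\cH$ be $R$-tangle-free, and consider the paths of length at most $R$ from a vertex $o$.
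\begin{enumerate}
\item[(a)] At most $2R+1$ of them end at a given vertex. In particular, $n\ge2^R$.
\item[(b)] There is a set of at most $2R+1$ unoriented edges outside which none of these paths uses an edge twice.
\item[(c)] For $r\le R/2$, at most $C_rn/R$ vertices of $\cH$ have a cycle in their ball of radius $r$.
\end{enumerate}
\end{lemm}

\begin{proof}
The ball of radius $R$ around $o$ is a tree of depth at most $R$ with at most one extra edge. A path from $o$ is determined by its end and by its signed number of passages through that edge. This gives (a), and $n\ge3^R/(2R+1)\ge2^R$. An edge used twice lies on the cycle or between $o$ and the cycle, which gives (b).

A ball of radius $R/2$ contains at most $C_r$ of the vertices in (c), because their balls of radius $r$ all contain the same cycle. Each vertex lies in at least $R/2$ balls of radius $R/2$. Double counting gives (c).
\end{proof}

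\subsection{A matrix Chernoff inequality}

We use Tropp's inequality in the form recorded in \cite{CD}.

\begin{theo}[{\cite[Theorem 1.1]{Tropp}}]
Let $H$ be a sum of independent positive semi-definite Hermitian $s\times s$ matrices, each of norm at most $b$, and let $\|\E H\|\le\mu$. Then $\bP(\|H\|\ge r)\le s(e\mu/r)^{r/b}$ for $r\ge e\mu$.
\end{theo}

With $r=e^2\mu+b(\log s+t)$, this probability is at most $e^{-t}$. Therefore
\begin{equation}\label{chern}
\|H\|_p\le e^2\|\E H\|+b(\log s+p),\qquad p\ge1 .
\end{equation}

\subsection{The fractal uncertainty principle}

Write $\Lambda(r)=\Lambda+[-r,r]$. For $t>0$ and $\chi\in C_c^\infty(\{x\ne y\})$, define an operator on $L^2(\R)$ by
\[
\mathcal B_{\chi,t}f(x)=t^{1/2}\int|x-y|^{it}\chi(x,y)f(y)\,dy .
\]

\begin{theo}[{\cite[Theorem 3]{DZa}; see also \cite{DZw}}]\label{fup}
Let $Y$ be a convex co-compact surface with limit set $\Lambda\subset\R$. Assume that, for all $\chi$ and all $\varrho\in(0,1)$,
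\[
\|\one_{\Lambda(t^{-\varrho})}\mathcal B_{\chi,t}\one_{\Lambda(t^{-\varrho})}\|=O\big(t^{-\beta+2(1-\varrho)}\big),\qquad t\to\infty .
\]
Then $G(Y)\le\frac12-\beta$.
\end{theo}

(In \cite{DZa} the operator acts on the circle, with $h=2/t$. The Cayley transform only changes $\chi$ and adds unimodular factors in $x$ and in $y$. For $\beta\le0$ the conclusion is classical.)

\section{Main results}

\subsection{Essential spectral gap theorems}

\begin{theo}\label{main1}
There are $R_0$ and $C$, depending only on the Schottky data of $X$, with the following property. Let $R\ge R_0$, let $\cH$ be $R$-tangle-free with $n$ vertices, and let $0<\eta\le1/R$. Then
\begin{equation}\label{upper}
G(X_\omega)\le\frac\delta2+C\left(\sqrt{\frac{\log(1/\eta)}{R}}+\frac{\log\log n}{R}\right)
\end{equation}
for all $\omega$ in an open subset of $\Omega$ of probability at least $1-1/n$.
\end{theo}

\begin{theo}\label{main2}
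For every $\varepsilon>0$ there is $R_\varepsilon$ with the following property. If $R\ge R_\varepsilon$, $\cH$ is $R$-tangle-free and $0<\eta\le1/R$, then
\[
G(X_\omega)\ge\frac\delta2-\varepsilon
\]
for all $\omega$ in a dense $G_\delta$ subset of $\Omega$.
\end{theo}

\begin{coro}\label{cor}
Draw $\pi_1,\dots,\pi_m$ independently and uniformly, and let $\eta=1/\log n$. With probability tending to $1$ over the cover, there is an open set $\Omega'\subset\Omega$ of probability at least $1-1/n$ on which
\[
G(X_\omega)\le\frac{\delta(X_\omega)}2+C\sqrt{\frac{\log\log n}{\log n}},
\]
and on a dense $G_\delta$ subset of which $G(X_\omega)=\delta(X_\omega)/2+o(1)$.
\end{coro}

\begin{proof}
The action is transitive with probability tending to $1$ \cite{Dixon}. Let $R=\lfloor\frac15\log_{2m}n\rfloor$. Exploring a ball of radius $R$ reveals at most $M=(2m)^{R+2}$ edges, and each closes a cycle with conditional probability $O(M/n)$. So $\cH$ is $R$-tangle-free except with probability $O(nM^4/n^2)=o(1)$. Now apply the two theorems and \eqref{dim}.
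\end{proof}

\subsection{Remarks on the various exponents}

Every $d\in(0,1)$ equals $\delta(X)$ for some $X$. By Corollary \ref{cor}, the closure of the set of all pairs $(\delta(Y),G(Y))$ therefore contains the whole segment $\{(d,d/2)\}$. At $\delta=\frac12$, for instance, the results quoted in the introduction place $G$ between $0$ and a number slightly below $\frac12$. Our surfaces have $G=\frac14+o(1)$.

Letting $d\to1$ gives
\[
\sup_Y G(Y)=\tfrac12 ,
\]
whereas the lower bounds of \cite{JN} never exceed $\frac14$. Thus the essential gap, which is positive for each surface by \cite{BD2}, has no positive lower bound valid for all convex co-compact surfaces.

When $R\asymp\log n$, the error in \eqref{upper} tends to zero as soon as $\eta=n^{-o(1)}$. Our argument does need a perturbation. The resonances of $X$ persist in $X_0$, so the same bound at $\omega=0$ would give $G(X)\le\delta/2$ for $X$ itself.

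\section{Proof of Theorem \ref{main1}}

Let $\Lambda\subset[0,1]$ be a limit set and $N\ge100$ an integer. Cut an interval $I$ into $N$ equal closed pieces, numbered $0,\dots,N-1$ from the left, and let $T_I$ be the set of numbers of the pieces that meet $\Lambda$. We first show that a single value of $N$ controls all frequencies.

\begin{prop}\label{scale}
Let $Y$ be a convex co-compact surface with limit set $\Lambda\subset[0,1]$. Assume that
\begin{equation}\label{hyp}
\big\|(e^{i\kappa pq/N})_{p\in T_I,\,q\in T_J}\big\|\le K
\end{equation}
for all intervals $I,J$ of length at most $1$ and all $\kappa\in[\frac12,2]$. Then $G(Y)\le\log(C_1K)/\log N$, where $C_1$ is an absolute constant.
\end{prop}

The sets $T_I$ and $T_J$ are dependent, and may be equal. We separate them as follows. Consider a matrix in which each row $u$ and each column $v$ carries a deterministic set, $D_u$ or $D_v'$, with at most $R$ elements. Suppose each row has a distinguished element $\ee_u\in D_u$. A set $U$ of rows and a set $V$ of columns are \emph{decoupled} if $S=\{\ee_u:u\in U\}$ satisfies
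\[
D_u\cap S=\{\ee_u\}\quad(u\in U),\qquad D'_v\cap S=\emptyset\quad(v\in V).
\]

\begin{prop}\label{dec}
Let $A$ be such a matrix, with $s$ columns and random entries of modulus at most $1$. Assume that no element is distinguished for more than $b$ rows. Then, for $p\ge1$,
\[
\|A\|_p\le\sqrt{Rbs}+11R^2\max_{(U,V)\ \mathrm{decoupled}}\|A_{U\times V}\|_p .
\]
\end{prop}

We now fix $N=\lfloor e^{c_0R}\rfloor$. We take $c_0>0$ so small that $N\le n$ and that all paths in the sets $\cP_\ee(1/N)$ have length at most $R$. Since $\eta R\le1$, Lemma \ref{dist} gives
\begin{equation}\label{size}
|I_u|\asymp\rho\qquad\text{for }u\in\cP_\ee(\rho),\quad 1/N\le\rho\le1 .
\end{equation}
Let $\mathcal F_a$ be the set of real M\"obius maps $\phi$ with $|\phi|\le4$ and $C_0^{-1}\le\phi'\le C_0$ on $I_a$, where $C_0$ is a large constant. Given oriented edges $\ee,\ff$ and maps $\phi\in\mathcal F_{a(\ee)}$, $\psi\in\mathcal F_{a(\ff)}$, put
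\[
x_u=\phi\big(g_{u^-}(c_{a(u)})\big),\qquad y_v=\psi\big(g_{v^-}(c_{a(v)})\big)
\]
for paths $u$ and $v$ beginning with $\ee$ and $\ff$ respectively. Define
\[
A(\ee,\ff,\phi,\psi)=\big(e^{iNx_uy_v}\big)_{u\in\cP_\ee(1/N),\ v\in\cP_\ff(1/N)} .
\]
Proposition \ref{dec} and \eqref{chern} lead to the following concentration result.

\begin{prop}\label{conc}
For $p=\log n$ and every integer $1\le q\le2\sqrt R$,
\[
\|A(\ee,\ff,\phi,\psi)\|_{2p}\le K_0:=N^{\delta/2}\,\eta^{-4q}\,N^{1/(2q)}\sqrt{p}.
\]
\end{prop}

Let us deduce the theorem. Each $\mathcal F_a$ is a compact subset of $PSL_2(\R)$, on which restriction to $I_a$ is Lipschitz for the uniform norm. It therefore has a $1/N$-net of size $CN^3$ in that norm. Let $\Omega'$ be the event that $\|A(\ee,\ff,\phi,\psi)\|<e^5K_0$ for all edges and all $\phi,\psi$ in the nets. This event is open. It involves at most $Cn^8$ matrices, and by Markov's inequality each condition fails with probability at most $n^{-10}$. Hence $\bP(\Omega')\ge1-1/n$.

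We claim that \eqref{hyp} holds on $\Omega'$ with $K=CK_0$. Given $I$, consider the paths $w$ from the vertex $1$ that are minimal subject to $|I_w|\le|I|$. Their intervals are disjoint, cover $\Lambda_\omega$ and have length $\asymp|I|$, so at most $C$ of them meet $I$. For such a $w$, with last edge $\ee$, the map
\[
\kappa\,(g_{w^-}-\min I)/|I|
\]
belongs to $\mathcal F_{a(\ee)}$ by Lemma \ref{dist}(a); this is what fixes $C_0$. Let $\phi$ be a nearest map in the net. If the piece number $j$ of $I$ meets $\Lambda_\omega\cap I_w$, then by \eqref{size} we have $|\kappa j/N-x_u|\le C/N$ for some $u\in\cP_\ee(1/N)$. Each $u$ arises for at most $C$ values of $j$. We treat $J$ in the same way, without the factor $\kappa$.

The matrix in \eqref{hyp} thus splits into at most $C$ blocks. Each block is a submatrix of some $A(\ee,\ff,\phi,\psi)$ in which $x_u,y_v$ are replaced by points $\tilde x_u,\tilde y_v$ within distance $C/N$. This replacement multiplies the entries by
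\[
e^{iN(\tilde x_u-x_u)\tilde y_v}\,e^{ix_uN(\tilde y_v-y_v)} .
\]
Entrywise multiplication by $e^{i\alpha_u\beta_v}$ increases the norm by a factor at most $\exp(\max|\alpha_u|\max|\beta_v|)$, as one sees by expanding the exponential. The claim follows.

Proposition \ref{scale} now gives, on $\Omega'$,
\[
G(X_\omega)\le\frac\delta2+\frac1{2q}+C\,\frac{q\log(1/\eta)+\log\log n}{R}.
\]
If $\log(1/\eta)\le R$, the choice $q=\lceil\sqrt{R/\log(1/\eta)}\,\rceil$ yields \eqref{upper}. Otherwise \eqref{upper} follows from $G\le\frac12$. This proves Theorem \ref{main1}.

\section{Proof of the decoupling, the concentration and the one-scale criterion}

\subsection{Proof of Proposition \ref{dec}}

Write $A=A^0+A^1$, where $A^0$ keeps the entries with $\ee_u\in D'_v$. Each column has at most $Rb$ such entries, so the Frobenius norm of $A^0$ is at most $\sqrt{Rbs}$.

Let $S_1,S_2$ be independent random sets, independent of $A$, each containing every element independently with probability $1/R$. Put
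\[
U=\{u:\ D_u\cap S_1=\{\ee_u\},\ \ee_u\in S_2\},\qquad V=\{v:\ D'_v\cap S_2=\emptyset\}.
\]
This pair is decoupled, since $\{\ee_u:u\in U\}\subset S_1\cap S_2$. The probability that $(u,v)\in U\times V$ is $0$ if $\ee_u\in D_v'$. Otherwise it equals $\alpha_u\beta_v$, where
\[
\alpha_u=R^{-2}(1-1/R)^{|D_u|-1}\ge\frac1{eR^2},\qquad \beta_v=(1-1/R)^{|D'_v|}\ge\frac14 .
\]
Padding $A_{U\times V}$ with zeros, we obtain
\[
A^1=\operatorname{diag}(\alpha_u)^{-1}\ \E_{S_1,S_2}[A_{U\times V}]\ \operatorname{diag}(\beta_v)^{-1}.
\]
Since $4e\le11$, Minkowski's inequality concludes the proof. \qed

\subsection{Proof of Proposition \ref{conc}}

Let $B=N^{1/q}$. Then $B\ge e^{c\sqrt R}$ exceeds any given constant. For $0\le j\le q$ and $z\in\cP_\ff(B^j/N)$, let $A_{j,z}=(e^{iNx_uy_v})$, where $u$ runs over $\cP_\ee(B^{-j})$ and $v$ runs over the extensions of $z$ in $\cP_\ff(1/N)$. This matrix has $s\le CB^{j\delta}$ columns. Set
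\[
M_j=\max_z\|A_{j,z}\|_{2p}.
\]
Then $M_0=1$, and $M_q$ is the quantity to be bounded. We fix $j\ge1$ and $z$, and write $\rho=B^{1-j}$.

\emph{Decoupling.} Each row $u$ has a prefix $\hat u\in\cP_\ee(\rho)$, which is proper because $B$ is large. Let $\ee_u$ be the last edge of $\hat u$, and let $D_u,D'_v$ be the sets of edges of $u,v$, all taken without orientation. By Lemmas \ref{dist}(c) and \ref{tangle}(a), an edge is distinguished for at most $b=CRB^\delta$ rows.

We discard the rows $u$ that use $\ee_u$ twice. By Lemma \ref{tangle}(b) there are at most $(2R+1)b$ of them, so they form a matrix of norm at most $C\sqrt{Rbs}$. Applying Proposition \ref{dec} to the other rows gives
\begin{equation}\label{step1}
\|A_{j,z}\|_{2p}\le CRB^{(j+1)\delta/2}+11R^2\max\|A'\|_{2p},
\end{equation}
where $A'$ runs over the decoupled submatrices with no discarded row.

\emph{Conditioning.} Fix such an $A'$, with rows $U$ and columns $V$. Let $\E'$ be the expectation conditional on the variables outside $S=\{\ee_u:u\in U\}$. The points $y_v$, $v\in V$, are then frozen, and the row $u$ depends only on the variable attached to $\ee_u$. Grouping the rows according to $\ee_u$, we write $A'^*A'$ as a sum of conditionally independent positive semi-definite matrices of norm at most $bs$. We claim that, for every $\omega$,
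\begin{equation}\label{mean}
\|\E'A'^*A'\|\le C\eta^{-1}B^\delta\max_{z'}\|A_{j-1,z'}\|^2 .
\end{equation}

Take a unit vector $(f_v)_{v\in V}$ and put $F(x)=\sum_vf_ve^{iNxy_v}$, so that $\|A'f\|^2=\sum_{u\in U}|F(x_u)|^2$. Orienting $\ee_u$ as in $u$, we have
\[
x_u=\phi\circ g_{\hat u^-}\big(g_{\ee_u}(\xi)\big),
\]
where $g_{\hat u^-}$ is frozen and $\xi$ is a frozen point of some $I_a$, $a\ne\overline{a(\hat u)}$. The upper right entry of the variable attached to $\ee_u$ generates translations, so the derivative of $g_{\ee_u}(\xi)$ in that entry has modulus at least $c$. By Fubini's theorem, $g_{\ee_u}(\xi)$ has density at most $C/\eta$. By \eqref{size}, $x_u$ then has density at most $C/(\eta\rho)$, and $|x_u-x_{\hat u}|\le C\rho$.

Fix an integrable $W\ge0$ with $W\ge1$ on $[-C,C]$ and Fourier transform supported in $[-1,1]$. Then
\[
\E'|F(x_u)|^2\le\frac C\eta\int|F(x_{\hat u}+\rho\tau)|^2W(\tau)\,d\tau .
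\]
Split $F=\sum_{z'}F_{z'}$ according to the prefix $z'\in\cP_\ff(B^{j-1}/N)$ of $v$. As a function of $\tau$, the term $F_{z'}$ has its frequencies in $N\rho\,\psi(I_{z'})$. These intervals are disjoint and have length $\asymp1$. Each term is therefore orthogonal in $L^2(W)$ to all but $C$ of the others. Since each $\hat u$ has at most $CB^\delta$ extensions, we obtain
\[
\E'\|A'f\|^2\le\frac{CB^\delta}\eta\int\sum_{z'}\sum_{\hat u\in\cP_\ee(\rho)}|F_{z'}(x_{\hat u}+\rho\tau)|^2\,W(\tau)\,d\tau .
\]
The shift by $\rho\tau$ only changes the phases of the $f_v$. So the inner sum is at most $\|A_{j-1,z'}\|^2\sum|f_v|^2$, where $v$ runs over the extensions of $z'$ in $V$. This proves \eqref{mean}.

\emph{The recursion.} We apply \eqref{chern} conditionally and take the $L^p$ norm. The maximum in \eqref{mean} has at most $Cn$ terms, so it costs a factor $(Cn)^{1/p}\le C$. Hence
\[
\|A'\|_{2p}^2\le C\eta^{-1}B^\delta M_{j-1}^2+CRB^{(j+1)\delta}p .
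\]
We insert this in \eqref{step1}. As $R_0\le R\le1/\eta$, the numbers $m_j=M_jB^{-j\delta/2}$ satisfy
\[
m_j\le\eta^{-3}\big(m_{j-1}+\sqrt{pB}\big).
\]
It follows that $m_q\le(2\eta^{-3})^q\sqrt{pB}\le\eta^{-4q}\sqrt{pB}$, as required. \qed

\subsection{Proof of Proposition \ref{scale}}

In this proof $C$ is absolute, while $O(\cdot)$ may depend on $N$ and $\chi$. Let $\Phi(x,y)=\log|x-y|$.

By a partition of unity, we may assume that $\chi$ is supported in a square of side $d/100$ centred at $(x_0,y_0)$, where $d=|x_0-y_0|\le2$. Expanding $\chi$ in an absolutely convergent Fourier series, we may replace it by the indicator of that square. For large $t$, choose $h\in[dN^{-2},dN^{-1}]$ and an integer $k\ge1$ with
\[
t\,h^2/d^2=N^k .
\]
The intervals of \emph{level} $j$ are those of the grid $hN^{-j}\mathbb Z$. At level $k$ their length is comparable to $1/t$, up to factors $O(1)$. Thus $\Lambda(t^{-\varrho})$ is covered by $O(t^{1-\varrho})$ sets, each of which is the union of the intervals of level $k$ meeting some translate of $\Lambda$.

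Let $\Lambda_1,\Lambda_2$ be two translates and $E_1,E_2$ the corresponding unions. Let $I^0\times J^0$ be one of the $O(1)$ products of intervals of level $0$ that meet the square. We will show that, for $f$ supported in $E_2\cap J^0$,
\begin{equation}\label{goal}
\Big\|\int e^{it\Phi(\cdot,y)}f(y)\,dy\Big\|_{L^2(E_1\cap I^0)}\le ChN^{-k}(C_1K)^k\|f\|_{L^2}.
\end{equation}
Since $N^k\le t$, Theorem \ref{fup} then applies with $\beta=\frac12-\log(C_1K)/\log N$, and the proposition follows.

We consider only grid intervals $I\subset I^0$ meeting $\Lambda_1$ and $J\subset J^0$ meeting $\Lambda_2$. Their left endpoints are $x_I$ and $y_J$. Extend $\Phi$ holomorphically in its first variable, and define
\[
F_J(z)=\int_Je^{it(\Phi(z,y)-\Phi(z,y_J))}f(y)\,dy,\qquad
\nu(I,J)=\sup_{|z-x_I|\le4|I|}|F_J(z)| .
\]
Let $\Sigma_j$ be the sum of $\nu(I,J)^2$ over $I$ of level $j$ and $J$ of level $k-j$.

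We have $\Phi_{xy}=(x-y)^{-2}$. For $j=0$, the imaginary part of the phase in $F_J$ is therefore at most $Ctd^{-2}h^2N^{-k}=C$ in modulus. The Cauchy--Schwarz inequality gives $\Sigma_0\le ChN^{-k}\|f\|^2_{L^2}$. The square of the left side of \eqref{goal} is at most $hN^{-k}\Sigma_k$. So it suffices to prove that $\Sigma_{j+1}\le(C_1K)^2\Sigma_j$.

Let $I$ have level $j$ and $J$ have level $k-j-1$. Denote their children meeting $\Lambda_1$ and $\Lambda_2$ by $I^{(p)}$ and $J^{(q)}$, numbered by position, and put $\zeta=(z-x_I)/|I|$. For $|\zeta|\le4$,
\[
t\big(\Phi(z,y_{J^{(q)}})-\Phi(z,y_J)\big)=\theta_q+\kappa q\zeta+r_q(\zeta),\qquad
\kappa=\frac{d^2}{(x_I-y_J)^2}\in[\tfrac12,2].
\]
Here $\theta_q$ is real, and $r_q$ is holomorphic with $|r_q|\le Ct|I||J|hd^{-3}=CNh/d\le C$. We expand $e^{i\theta_q+ir_q}F_{J^{(q)}}$ in powers of $\zeta$. Cauchy's estimates give
\[
F_J(z)=\sum_{l\ge0}\zeta^l\sum_qf_{l,q}\,e^{i\kappa q\zeta},\qquad |f_{l,q}|\le C4^{-l}\nu(I,J^{(q)}).
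\]
On the disc attached to $I^{(p)}$, we have $\zeta=(p+\tau)/N$ with $|\tau|\le4$, so $|\zeta|\le2$. Expanding $e^{i\kappa\tau q/N}$ as well, we obtain
\[
\nu(I^{(p)},J)\le\sum_{l,l'\ge0}2^l\,\frac{8^{l'}}{l'!}\,\Big|\sum_qe^{i\kappa pq/N}(q/N)^{l'}f_{l,q}\Big| .
\]
Hypothesis \eqref{hyp}, applied to translates of $I$ and $J$, and Minkowski's inequality yield
\[
\sum_p\nu(I^{(p)},J)^2\le(C_1K)^2\sum_q\nu(I,J^{(q)})^2 .
\]
Summing over $I$ and $J$ completes the proof. \qed

\section{Proof of Theorem \ref{main2}}

We may assume that $\sigma:=\delta/2-\varepsilon$ is positive. For a loop $w$, let $b_w=\ell_w^\#/(1-e^{-\ell_w})$, where $\ell_w^\#$ is the primitive length. Define
\[
S_{T,L}(\omega)=\sum_wb_w\,e^{-iT\ell_w}e^{-(\ell_w-L)^2/4},
\]
where loops are counted up to rotation. By Lemma \ref{dist}(a), this function is continuous on $\Omega$. We show that a large gap makes it small, and that it cannot be small on an open set.

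\subsection{A consequence of the gap}

\begin{lemm}\label{small}
If $G(X_\omega)<\sigma$, then for some integer $M$ the point $\omega$ belongs to the closed set
\[
\Omega_M=\big\{\omega:\ |S_{T,L}(\omega)|\le MT^2e^{\sigma L}\text{ for all }T\ge M,\ 0\le L\le T\big\}.
\]
\end{lemm}

\begin{proof}
Constants may depend on $\omega$ here. The function $Z=Z_{X_\omega}$ satisfies $\log|Z(s)|\le O(1+|s|^2)$; see \cite{GLZ} or \cite[Chapter 15]{Bor}. Choose $\sigma'$ with $G(X_\omega)<\sigma'<\sigma$. For large $t$, apply the Borel--Carath\'eodory inequality to $\log Z$ on the disc of centre $2+it$ and radius $2-\sigma'$. It gives $Z'/Z=O(t^2)$ on the segment $[\sigma,2]+it$.

On $\Re s=2$ we have $Z'/Z=\sum_wb_we^{-s\ell_w}$, and hence
\[
S_{T,L}=\frac1{i\sqrt\pi}\int_{\Re s=2}\frac{Z'}{Z}(s)\,e^{(s-iT)^2+(s-iT)L}\,ds .
\]
Move the part $|\Im s-T|\le T/2$ of the contour to $\Re s=\sigma$. It contributes $O(T^2e^{\sigma L})$. The other parts contribute $O(T^2e^{2L-T^2/4})=O(1)$.
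\end{proof}

\subsection{Geodesics determined by their gradients}

Fix a small $\rho>0$ and an integer $Q\ge2$. In what follows $j\to\infty$. The constants in $O(\cdot)$ may depend on everything except $j$, while $c,C$ still depend only on $X$.

\begin{lemm}\label{family}
Let $R$ be large in terms of $\rho$ and $Q$. For all large $j$, there is a set $\cW$ of primitive loops, distinct up to rotation and reversal, such that:
\begin{enumerate}
\item[(a)] $\log|\cW|\ge Qj\log(c\rho^{-\delta})-O(1)$;
\item[(b)] $1\le\ell_w\le L_j:=(1+C\eta)Qj\log(C/\rho)+O(1)$ on $\Omega$, for $w\in\cW$;
\item[(c)] $|\nabla_\omega(\ell_w-\ell_{w'})|\ge\rho^{C_2j}$ on $\Omega$, for $w\in\cW$ and every loop $w'$ other than $w$ and its reverse.
\end{enumerate}
The constant $C_2$ depends only on $X$.
\end{lemm}

\begin{proof}
\emph{The gradient.} We recall the classical variation formula; compare \cite{Gold}. A hyperbolic $g$ with translation length $\ell$, attracting point $x$ and repelling point $y$ equals $\pm(\cosh\frac\ell2+\sinh\frac\ell2\,V(x,y))$, where
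\[
V(x,y)=\frac1{x-y}\begin{pmatrix}x+y&-2xy\\2&-x-y\end{pmatrix}.
\]
Differentiating the trace gives $\frac d{d\tau}\ell(e^{\tau Y}g)|_{\tau=0}=\tr(YV(x,y))$ for $Y\in\mathfrak{sl}_2(\R)$.

Let $\ee$ have label $a\le m$. For each passage of a loop $w$ through $\ee$ or $\bar\ee$, rotate $w$, and reverse it if necessary, so that it starts with that passage through $\ee$. Its fixed points then satisfy $x\in I_a$ and $y\in\bigcup_{b\ne a}I_b$. Let $V_\ee(w)$ be the sum of $V(x,y)$ over all passages. By the product rule, $V_\ee(w)$ represents the derivative of $\ell_w$ under left multiplication of $g_\ee$. The chart $\omega_\ee\mapsto g_\ee$ is uniformly non-degenerate, so
\begin{equation}\label{grad}
\|V_\ee(w)-V_\ee(w')\|\le C|\nabla_\omega(\ell_w-\ell_{w'})| .
\end{equation}

\emph{Gates.} The quantity $\Theta(x,y)=(x+y-2c_a)/(y-x)$ is a linear function of $V(x,y)$. It is positive, because $|x-c_a|<|y-c_a|$. Let $\theta_a>0$ be its minimum over points $x\in I_a$ and $y\notin I_a$ of the limit set of $\Gamma$. Let $a_1a_2\cdots$ and $b_1b_2\cdots$ be the reduced words coding a minimizing pair, so that $a_1=a\ne b_1$. The \emph{gate} of $\ee$ is the path labelled $\bar b_r\cdots\bar b_1a_1\cdots a_r$ whose $(r+1)$-st edge is $\ee$.

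We take for $r\ge2$ a large constant, and $\eta$ is small. By the exponential decay in Lemma \ref{dist}(a) and continuity, every passage has $\Theta\ge0.9\,\theta_a$, and a passage along the gate has $\Theta\le1.1\,\theta_a$.

Suppose that $w$ has exactly one passage through the unoriented edge $\ee$, along the gate, and that $\|V_\ee(w)-V_\ee(w')\|\le\tau\le c$. Then $w'$ also has exactly one passage: the total of $\Theta$ would be $0$ with none, and at least $1.8\,\theta_a$ with two or more. The first column of $V$ determines $x$, so the two attracting points are within $C\tau$ of each other. On the other hand, points whose codings separate after a common prefix $u$ are at distance at least $c|I_u|\ge ce^{-C|u|}$. We conclude that
\begin{equation}\label{follow}
w\text{ and }w'\text{, read periodically from }\ee\text{, agree for }c\log(1/\tau)-C\text{ steps.}
\end{equation}

\emph{Marked edges.} Let $r_1\le C\log(1/\rho)$ bound the lengths of the paths in all $\cP_\ff(\rho)$, and put $r_2=2(r+r_1+1)$. We mark edges $\ee_1,\dots,\ee_Q$, with labels at most $m$, so that:
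\begin{itemize}
\item their mutual distances exceed $r_2$;
\item the balls of radius $r_2$ around their endpoints are trees;
\item the graph $\cH'$ obtained by deleting them is connected.
\end{itemize}
This can be done greedily. At each stage, more than $n-Q$ edges lie outside a spanning tree of the remaining graph. By Lemma \ref{tangle}, the first two conditions exclude at most $C_{r_2}(n/R+Q)<n-Q$ edges.

The gate of $\ee_i$ uses $\ee_i$ once and uses no other marked edge. The graph $\cH'$ is connected with minimum degree at least $3$, so its non-backtracking walk is irreducible. Hence any two of its oriented edges are the first and last edges of a path in $\cH'$ of length $O(1)$.

\emph{The family.} From a given vertex, all paths of length at most $r_1$ that contain a marked edge begin with the same edge. So every path in $\cH'$ has a continuation $\ff$ for which all the paths of $\cP_\ff(\rho)$ lie in $\cH'$. There are at least $c\rho^{-\delta}$ of these, and none is a prefix of another. Repeating this $j$ times gives at least $(c\rho^{-\delta})^j$ paths $u$ in $\cH'$ with $\lambda_u\ge(c\rho)^j$ and $j\le|u|\le jr_1$.

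Choose $Q$ such paths $u_1,\dots,u_Q$. Form a loop by following the gate of $\ee_1$, then $u_1$, then the gate of $\ee_2$, then $u_2$, and so on, with connections of length $O(1)$ in $\cH'$. Let $\cW$ be the set of these loops. Each passes through every $\ee_i$ exactly once, and in the positive direction. So each is primitive, and its reverse is not in $\cW$. Each arises from $O(1)$ choices, which gives (a). Lemma \ref{dist} gives (b).

Suppose that (c) fails at some $\omega$. Consecutive marked edges of $w$ are at most $Cj\log(1/\rho)+O(1)$ steps apart. If $C_2$ is large, \eqref{grad} and \eqref{follow} show that $w'$ passes exactly once through each $\ee_i$, and that from there it follows $w$ up to and including the next marked edge. Orient $w'$ so that it passes positively through $\ee_1$. Going once around the marked edges, we find $w'=w$.
\end{proof}

\subsection{End of the proof}

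By Lemma \ref{small} and Baire's theorem, it suffices to show that every $\Omega_M$ has empty interior. Suppose not, and let $\psi\ge0$ be a smooth function of integral $1$ with compact support in $\Omega_M$. Put
\[
T=\rho^{-4C_2j},\qquad P(\omega)=\sum_{w\in\cW}e^{-iT\ell_w(\omega)} .
\]
For $0\le L\le L_j$, we expand $\int\psi|P|^2$ and $\int\psi\,S_{T,L}\overline P$ as sums over pairs $(w,w')$ with $w\in\cW$.

If $w'$ is neither $w$ nor its reverse, the gradient of $\ell_w-\ell_{w'}$ is at least $T^{-1/4}$. We integrate by parts $k$ times and use Lemma \ref{dist}(b). The corresponding term is
\[
O\big(T^{-k/2}(|w|+|w'|)^{C_k}\big),
\]
with an extra factor $\sup_\Omega e^{-(\ell_{w'}-L)^2/8}$ in the second integral. There are at most $n(2m)^l$ loops with $l$ edges, and their lengths are $\asymp l$. These terms therefore sum to $O(T^{-k/2}e^{CL_j})$. Since $L_j=O(\log T)$, this is $O(1)$ for a large fixed $k$.

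It follows that $\int\psi|P|^2=|\cW|+O(1)$ and
\[
\int\psi\,S_{T,L}\overline P=2\sum_{w\in\cW}\int\psi\,b_w\,e^{-(\ell_w-L)^2/4}+O(1).
\]
We have $b_w\ge1$ and $1\le\ell_w\le L_j$ for $w\in\cW$. So the average of the main term over $L\in[0,L_j]$ is at least $|\cW|/L_j$. Choose an $L$ at which it is at least this large. For large $j$, the Cauchy--Schwarz inequality and the definition of $\Omega_M$ give
\[
|\cW|^{1/2}=O\big(L_j\,T^2e^{\sigma L_j}\big).
\]
Take logarithms, divide by $Qj\log(1/\rho)$, and let $j\to\infty$. We obtain
\[
\frac\delta2\le\sigma+C\left(\frac1{\log(1/\rho)}+\frac1Q+\eta\right).
\]
This contradicts $\sigma=\delta/2-\varepsilon$ once $\rho$ is small, $Q$ is large, and $R_\varepsilon$ is large in terms of $\rho$, $Q$ and $\varepsilon$. This proves Theorem \ref{main2}.

\end{document}
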